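\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\bF}{\mathbb F}\newcommand{\bQ}{\mathbb Q}
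\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{f^{[*]}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\coker}{coker}

\title[Weak Beauville--Bogomolov with a simply connected factor]{The weak Beauville--Bogomolov decomposition with a simply connected factor in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G17, 14J32, 14F35}
\keywords{Beauville--Bogomolov decomposition, \'etale fundamental group, nef anticanonical class}

\begin{document}

\begin{abstract}
We prove that a smooth projective variety with numerically trivial canonical class in characteristic $p>0$ becomes, after an \'etale cover and an infinitesimal torsor, the product of an abelian variety and a \emph{simply connected} projective scheme. There is no ordinarity hypothesis and no restriction on $p$ or on the dimension. We also show that the \'etale fundamental group of every smooth projective variety with nef anticanonical class is virtually abelian. This answers a question of Patakfalvi and Zdanowicz.
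\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical motivation}

A complex projective manifold $X$ with $K_X\equiv0$ has a finite \'etale cover $B\times V$, with $B$ an abelian variety and $V$ simply connected \cite{Bog,Bea}. This weak form of the Beauville--Bogomolov decomposition has two halves. The first is that the Albanese morphism splits after an isogeny. It produces a factor $V$ with $\wh q(V)=0$, where the \emph{augmented irregularity} $\wh q$ is the largest dimension of the Albanese variety of a finite \'etale cover. The second is that such a factor has finite fundamental group. The classical proof of the second half uses a Ricci-flat metric.

In characteristic $p$, Patakfalvi and Zdanowicz established the first half for weakly ordinary varieties \cite[Theorem 1.1]{PZ}. After work of Ejiri \cite{Eji} and Ejiri--Patakfalvi \cite{EP}, Fan and Zhang removed all hypotheses on Frobenius. From now on the base field $k$ is algebraically closed of characteristic $p>0$, and $\pi_1$ is the \'etale fundamental group.

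\begin{theorem}[{\cite[Theorem 1.1 and Corollary 1.3]{FZ}}]\label{thm:FZ}
Let $X$ be a smooth projective variety such that $-K_X$ is numerically equivalent to a semi-ample $\bQ$-divisor. Then $X\to\Alb_X$ is a fibration, and there is an isogeny $B\to \Alb_X$ such that $X\times_{\Alb_X}B\cong B\times V$ over $B$, where $V$ is the fiber over the origin.
\end{theorem}

The second half is the subject of the question raised in \cite[\S12.1]{PZ}: is $\pi_1(X)$ virtually abelian when $K_X$ is trivial? The answer was known for globally $F$-split varieties with $\wh q(X)\ge\dim X-2$, where $V$ is at most a surface (\cite[\S12.1]{PZ}, \cite[Corollary 1.13]{Eji}). See \cite[Remark 1.8]{BPZ} for a recent list of known cases. In this article we prove the second half in general.

\subsection{List of the results}

\begin{theorem}[{\scshape Weak Beauville--Bogomolov decomposition}]\label{thm:BB}
Let $X$ be a smooth projective variety with $K_X\equiv0$ or, more generally, with $-K_X$ numerically equivalent to a semi-ample $\bQ$-divisor. Then there are finite morphisms
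\[ B\times V\to Z\to X \]
such that
\begin{enumerate}
\item $Z\to X$ is a connected \'etale cover, and $B\times V\to Z$ is a torsor under an infinitesimal subgroup scheme of $B$,
\item $B$ is an abelian variety of dimension $\wh q(X)$, and
\item $V$ is a connected projective local complete intersection scheme with $\pi_1(V)=1$.
\end{enumerate}
If $K_X\sim0$, then $\omega_V\cong\cO_V$.
\end{theorem}

\begin{corollary}\label{cor:ordinary}
If $X$ is weakly ordinary and $K_X\sim0$, then the strongly $F$-regular factor $V$ of \cite[Theorem 1.1]{PZ} can be chosen simply connected.
\end{corollary}

For the fundamental group, nefness is enough. Over $\mathbb C$ the following statement goes back to P\u aun \cite{Pau}.

\begin{theorem}[{\scshape Virtual abelianity}]\label{thm:pi1}
If $X$ is a smooth projective variety with $-K_X$ nef, then $\pi_1(X)$ has an open abelian subgroup.
\end{theorem}

Both theorems rest on the next one. For a quotient $\Gamma$ of $\pi_1(X)$, we say that a subvariety $Z\subseteq X$ has \emph{finite monodromy} if the absolute Galois group of $k(Z)$ has finite image in $\Gamma$.

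\begin{theorem}[{\scshape Shafarevich morphism}]\label{thm:Sh}
Suppose that $k$ is uncountable. Let $X$ be a smooth projective variety with $-K_X$ nef, and let $\Gamma$ be an infinite quotient of $\pi_1(X)$. Then there are a finite \'etale cover $X'\to X$ and a fibration $X'\to Y$ such that
\begin{enumerate}
\item $Y$ is smooth and projective, $\dim Y>0$, and $\Omega_Y$ is numerically flat,
\item every subvariety with finite monodromy through a very general point of $X'$ is contracted, and
\item $\pi_1(X')\to\Gamma/\Gamma_0$ factors through $\pi_1(Y)$, for some finite normal subgroup $\Gamma_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The form of Theorem \ref{thm:BB} is forced by examples. The infinitesimal torsor cannot be omitted \cite[\S13]{PZ}, and $V$ cannot always be chosen reduced (\cite[\S14]{PZ}, \cite[Example 1.5]{FZ}). We use the smoothness of $X$ in an essential way, and we make no claim about the singular pairs treated in \cite{PZ}.
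\end{remark}

\subsection{Outline of the proof}

\subsubsection{The base}
We start from the rational Shafarevich map $f\colon X\dashrightarrow S$ of Koll\'ar and Campana \cite{Kol,Cam}. A fixed ample divisor on $S$ separates more and more jets on the covers given by $\Gamma$ (Section \ref{sec:Sh}); compare \cite{DD} over $\mathbb C$.

\subsubsection{Semi-positivity and slopes}
The fibers of $f$ may be non-reduced, so the semi-positivity theorems of \cite{PZ} do not apply. Over an abelian variety, Ejiri and Patakfalvi \cite{EP} avoid this problem by using isogenies to make an ample class small. Our covers need not make any class divisible. We make up for this by a Diophantine argument modelled on the rationality theorem (Section \ref{sec:pos}). In Section \ref{sec:slopes} we deduce that the pullback of $K_S$ is numerically trivial.

\subsubsection{Numerical flatness}
As in the complex strategy of \cite{CCM}, we pull direct images back to $X$ and prove that they are numerically flat there (Section \ref{sec:flat}). Doing so for all their Frobenius pushforwards allows us to turn $f$ into a morphism to a smooth base $Y$ (Section \ref{sec:morphism}).

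\subsubsection{Nori fundamental group scheme}
It remains to find an \'etale cover of $Y$ with non-trivial Albanese variety (Section \ref{sec:Nori}). Over a finite field, we show that the identity component of the Nori fundamental group scheme is virtually solvable and has the Tate module of a $p$-divisible group as a subquotient. We control the monodromy of this Tate module by crystalline companions \cite{Ked1,Ked2} and the constancy of slopes proved in \cite{BPZ}.

\section{General preliminaries}

\subsection{Notation}
Unless stated otherwise, $X$ is a smooth projective variety of dimension $n$, and $H$ is a very ample divisor on it. We write $F$ for the absolute Frobenius, and $q=p^e$, $q'=p^{e'}$, $q_i=p^{e_i}$. Fujita vanishing is used over arbitrary fields \cite{Kee}.

\subsection{Degrees and slopes}
A \emph{degree} is a linear form $\delta$ on $N^1(X)_\bR$ that is non-negative on effective divisors. The basic example is $\deg D=D\cdot H^{n-1}$. Recall that the pseudo-effective classes with $\deg\le1$ form a compact set. For a torsion-free sheaf we put $\mu(\cF)=c_1(\cF)/\rk\cF$, and we call $\delta\mu(\cF)$ its slope. On a finite cover of $X$ we compute degrees by pushing forward and dividing by the degree of the cover. Maximal destabilizing subsheaves exist and are unique for every degree; the argument of \cite[\S2]{GKP} is independent of the characteristic. Hence Galois \'etale pullback preserves semistability.

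For a vector bundle $\cF$ on a smooth variety $W$, the powers of the ideal of the diagonal filter $F^{e*}F^e_*\cF$. The graded pieces are
\begin{equation}\label{eq:filtration}
\cF\otimes T^i,\qquad T^i=\big(\operatorname{Sym}\Omega_W/(q\text{-th powers of }\Omega_W)\big)_i ,
\end{equation}
and $c_1(T^i)$ is a multiple of $K_W$. Moreover,
\begin{equation}\label{eq:slope}
\mu(F^e_*\cF)=\frac1q\,\mu(\cF)+\frac{q-1}{2q}\,K_W .
\end{equation}

\subsection{Numerically flat bundles}
A vector bundle is \emph{numerically flat} if it and its dual are nef. This can be tested after a surjective pullback. We use the following results of Langer.

\begin{proposition}[{\cite[\S4, \S5]{Lan11}, \cite{Lan04}}]\label{prop:Langer}
Numerically flat bundles on $X$ are closed under tensor products, extensions, kernels and cokernels, and those of a given rank form a bounded family. A reflexive sheaf is a numerically flat bundle if and only if it is strongly $H$-semistable and $\operatorname{ch}_1\cdot H^{n-1}=\operatorname{ch}_2\cdot H^{n-2}=0$. Tensor products of strongly $H$-semistable sheaves are strongly $H$-semistable modulo torsion.
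\end{proposition}

\subsection{Virtually spanned sheaves}
Fix a quotient $\Gamma$ of $\pi_1(X)$. Up to the end of Section \ref{sec:morphism}, a \emph{cover} is a Galois \'etale cover given by an open normal subgroup of $\Gamma$. There are countably many. A sheaf is \emph{spanned} if it is generically generated by global sections, and \emph{virtually spanned} if its pullback to some cover is spanned. In the latter case its first Chern class is $\bQ$-effective.

\begin{lemma}\label{lem:det}
Let $\cF$ be reflexive and virtually spanned, and let $x$ be a closed point at which $\cF$ is locally free. Then, on some cover, the global sections span a subspace of codimension at most $\deg c_1(\cF)$ in the fiber at each point over $x$.
\end{lemma}

\begin{proof}
Take a cover, of degree $a$, on which $\cF$ is spanned. By symmetry the codimension $c$ is the same at the $a$ points over $x$. The determinant of $\rk\cF$ generically independent sections vanishes to order at least $c$ at each of them. The pushforward of its divisor has degree $a\deg c_1(\cF)$ and multiplicity at least $ac$ at $x$. Since $H$ is very ample, the multiplicity is at most the degree.
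\end{proof}

\begin{lemma}\label{lem:module}
Let $\delta$ be a degree, and let $\cB$ be a coherent torsion-free $\cO_X$-algebra. Suppose that there are virtually spanned, torsion-free, generically free $\cB$-modules $\cM\ne0$ of arbitrarily small slope. Then no $F^{j*}\cB$ has a subsheaf of positive degree.
\end{lemma}

\begin{proof}
Frobenius pullback preserves the hypothesis, so we may take $j=0$. Let $\cP\subseteq\cB$ be semistable of positive slope, and pass to a cover on which $\cM$ is spanned. A non-zero element of the generic fiber of $\cB$ acts on that of $\cM$ with rank at least $\rk\cM/\rk\cB$. So the image of $\cP\otimes H^0(\cM)\to\cM$ has at least this rank, and its slope is at least $\delta\mu(\cP)$. The cokernel is spanned and has non-negative degree. Hence $\delta\mu(\cM)\ge\delta\mu(\cP)/\rk\cB$ for every $\cM$, a contradiction.
\end{proof}

\section{The Shafarevich fibration}\label{sec:Sh}

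\emph{In Sections \ref{sec:Sh}--\ref{sec:morphism}, the field $k$ is uncountable and $\Gamma$ is infinite.} Over $\mathbb C$ the next statement is due to Koll\'ar and Campana \cite{Kol,Cam}. We include a proof that works in any characteristic.

\begin{proposition}\label{prop:Sh}
There is a dominant rational map $f\colon X\dashrightarrow S$, with $\dim S>0$ and $k(S)$ algebraically closed in $k(X)$, such that a subvariety through a very general point has finite monodromy if and only if $f$ contracts it.
\end{proposition}

\begin{proof}
Let $k_0\subseteq k$ be a countable algebraically closed field over which $X$ and all covers are defined. Call $x\in X(k)$ \emph{generic} if it lies on no proper $k_0$-subvariety. The group $\Aut(k/k_0)$ acts transitively on generic points. Among the subvarieties with finite monodromy that contain a generic point, choose $Z$ of maximal dimension. Then $Z\ne X$. Let $k_1\supseteq k_0$ be a countable algebraically closed field of definition of $Z$, and let $y\in Z(k)$ be generic over $k_1$.

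\emph{We claim that $Z$ contains every subvariety $Z'\ni y$ with finite monodromy.} Choose a finitely generated extension $E$ of $k_1(y)$ over which the normalization of $Z'$ and a point of it above $y$ are defined. The fundamental group of this $E$-variety is the semidirect product of its geometric fundamental group and $\Gal(E)$, the latter embedded by the chosen point. Both factors have finite image in $\Gamma$. So if $z$ is a generic point of $Z'$ over $E$, then $\Gal(E(z))$ has finite image. As $E(z)$ is finitely generated over $k_1(z)$, so does $\Gal(k_1(z))$. The closure of $z$ over $k_1$ therefore has finite monodromy. It contains $Z'$, hence $y$, hence $Z$. By maximality it equals $Z$, which proves the claim.

Thus every generic point $x$ lies on a largest subvariety $Z_x$ with finite monodromy. The Chow point of $Z_x$ is fixed by $\Aut(k/k_0(x))$, so a Frobenius twist of it depends rationally on $x$. The fiber of this rational map through $x$ has closure $Z_x$. We take for $k(S)$ the algebraic closure in $k(X)$ of the function field of the image.
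\end{proof}

The monodromy of the geometric generic fiber is a finite normal subgroup $\Gamma_0$. We replace $\Gamma$ by $\Gamma/\Gamma_0$. Then each cover $X'$ has function field $k(X)\otimes_{k(S)}k(S')$ for a Galois extension $k(S')/k(S)$. By flattening, we choose a normal projective model $S$ for which the normalized graph $g\colon\wh X\to S$ of $f$ is equidimensional. We let $S'$ be the normalization of $S$ in $k(S')$. All the $S'\to S$ are \'etale over a very general point, so subvarieties through such a point have a monodromy in $\Gamma$.

\begin{lemma}\label{lem:base}
\begin{enumerate}
\item Every curve through a very general point of $S$ has infinite monodromy.
\item The morphism $\wh X\to X$ is an isomorphism along the generic fiber of $g$.
\item After replacing $X$ by a cover, every $S'\to S$ is \'etale in codimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the preimage of the curve would contradict Proposition \ref{prop:Sh}.

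(2) The exceptional locus of $\wh X\to X$ is covered by contracted curves. These have trivial monodromy and are not contracted by $g$. By (1), they miss a very general fiber.

(3) Let $W\subseteq\wh X$ be a subvariety that is generically finite of degree $a$ over $S$. Every $S'\to S$ becomes \'etale over the normalization of $W$. So the inertia subgroups of $\Gamma$ at prime divisors of $S$ have order at most $a$. They are trivial unless the separable part of $k(W)/k(S)$ ramifies there. Hence there are finitely many conjugacy classes of them, and some open normal subgroup meets them all trivially.
\end{proof}

\begin{setting}\label{set}
We replace $X$ by the cover in (3), and put $s=\dim S$. Let $U\subseteq X$ be the open set where $f$ is defined and maps to the regular locus of $S$. Its complement has codimension at least two, and it contains the generic fiber $X_\eta$, a regular projective $k(S)$-scheme. The map $f\colon U\to S^\circ:=f(U)$ is faithfully flat, and $f_*\cO_U=\cO_{S^\circ}$. By purity, each $S'\to S$ restricts to an \'etale cover $S'^\circ\to S^\circ$. We use these covers to define virtually spanned sheaves on $S^\circ$.

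For a reflexive sheaf $\cF$ on $S^\circ$, we write $\fs\cF$ for the reflexive extension of $f^*\cF$ to $X$. A divisor on $S^\circ$ and the closure of its pullback are denoted by the same letter, and such divisors on $X$ are called \emph{basic}. For a divisor $G$ on $X$ we put
\[ \cE(G)=f_*\cO_U(G). \]
This sheaf is coherent and reflexive. Indeed, over a codimension one point of $S^\circ$ the fiber of $g$ is connected and meets $U$, so Zariski's lemma bounds the poles of a section along the components outside $U$. For basic $N$ we have $\cE(G+N)=\cE(G)(N)$.
\end{setting}

\begin{proposition}\label{prop:jets}
There is an effective very ample divisor $M$ on $S$ with the following property. For every $\eps>0$ there is a cover on which $F^e_*\cO(\lfloor\eps q\rfloor M)$ separates $1$-jets at a general point, for all $e\gg0$. In particular, these sheaves are virtually spanned.
\end{proposition}

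\begin{proof}
Let $H_S$ be very ample on $S$, and let $\pi\colon S'\to S$ be a cover. For $e\gg0$ the sheaf $F^e_*(\pi_*\omega_{S'})\otimes\cO((s+1)H_S)$ is $0$-regular, by Serre vanishing. The Frobenius trace then shows that $\pi_*\omega_{S'}((s+1)H_S)$ is spanned. We have $K_{S'}=\pi^*K_S$. So if we choose $M\ge K_S+(s+1)H_S$, then $H^0(S',M)$ spans $k(S')$ over $k(S)$ for every $S'$.

Let $y\in S$ be very general. Then $H^0(S',M)$ maps onto the functions on the fiber $S'_y$, for every $S'$. A compatible choice of points over $y$ embeds $W=\bigcup H^0(S',M)$ in $(\wh\cO_{S,y},\fm)$.

\emph{We claim that $W\cap\fm^j$ generates an $\fm$-primary ideal, for every $j>0$.} This ideal is generated by sections $u_1,\dots,u_a$ living on one cover $S'$. If the claim fails, they vanish on a branch of a curve in $S'$, and so does all of $W\cap\fm^j$. Let $T''$ be the irreducible curve containing this branch in a higher cover $S''$. The restriction of $H^0(S'',M)$ to $T''$ has dimension at most $\dim\wh\cO/\fm^j$. But by Lemma \ref{lem:base}(1) the number of points of $T''$ over $y$ is unbounded, and $H^0(S'',M)$ interpolates arbitrary values at them. This proves the claim.

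Choose $m_1$ such that $H^0(S,m_1M)$ maps onto $\wh\cO/(u_1,\dots,u_a)$. By induction on $b$, the space $H^0(S',(m_1+b)M)$ maps onto $\wh\cO/(u_1,\dots,u_a)^b$, and hence onto $\wh\cO/\fm^{jb}$. Take $j>2s/\eps$. Then $H^0(S',\lfloor\eps q\rfloor M)$ maps onto $\wh\cO/\fm^{2sq}$ for $e\gg0$, and $\fm^{2sq}\subseteq(\fm^{[q]})^2$.
\end{proof}

\section{Semi-positivity}\label{sec:pos}

\emph{In Sections \ref{sec:pos}--\ref{sec:morphism} we work in Setting \ref{set}, with $M$ as above, and we assume that $-K_X$ is nef.}

We call a $\bQ$-divisor $P$ on $X$ \emph{$\eta$-ample} if its augmented base locus misses $X_\eta$. That is, for some ample $\bQ$-divisor $A_0$, a multiple of $P-A_0$ has no base point on $X_\eta$. This is an open numerical condition. It is preserved by adding nef divisors and effective basic divisors.

\begin{lemma}\label{lem:eta}
\begin{enumerate}
\item If $G_i$ are divisors, $l_i\to\infty$, and $G_i/l_i$ converges numerically to an $\eta$-ample $P$, then $\cE(G_i)$ is spanned for $i\gg0$.
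\item If $G$ is very ample on $X_\eta$, and $\cE(G)$ separates $1$-jets at a general point of some cover, then $G$ is $\eta$-ample.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $G'=a(P-A_0)$ be free on $X_\eta$. Write $G_i=\lfloor l_i/a\rfloor G'+A_i$, so that $A_i/l_i\to A_0$. For $i\gg0$, Fujita vanishing shows that the sections of $A_i$ restrict onto those on a general fiber. So $\cE(A_i)$ is spanned. It also shows that
\[ H^0(X,G')\otimes H^0(X_\eta,A_i+bG')\to H^0(X_\eta,A_i+(b+1)G') \]
is surjective for all $b\ge0$.

(2) On the cover, $|G|$ defines a map that is regular and unramified along a general fiber. The Stein factorization of its normalized graph is an isomorphism there, so $aG-H$ is free along that fiber for $a\gg0$. The same holds on the conjugate fibers, and we conclude by taking norms.
\end{proof}

\begin{theorem}\label{thm:pos}
Let $L$ be an ample divisor and let $N$ be a basic $\bQ$-divisor. If $A=L+N$ is big, then it is $\eta$-ample.
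\end{theorem}

\begin{proof}
Suppose not, and let $\tau\ge0$ be the infimum of the $t$ for which $A+tM$ is $\eta$-ample. After subtracting a small multiple of $M$ from $A$ and rescaling, we may assume that $\tau>0$, that $A$ is integral, and that $A$ has a section $\gamma\ne0$.

Since $X$ is smooth, there is $e_1$ such that multiplication by $\gamma$ followed by the trace gives a surjection $F^{e_1}_*\cO((1-q_1)K_X-A)\to\cO$. Put $\beta=1/(q_1-1)$. For integers $m$ and $a$, and for $q$ a power of $q_1$, set
\[ G=mA+aM,\qquad G_q=qG+(1-q)K_X-\beta(q-1)A. \]
Twisting gives surjections $F^{e_1}_*\cO(G_{qq_1})\to\cO(G_q)$, whose kernels are the twists of a fixed sheaf by $G_q$. On $X_\eta$ the divisor $A$ is ample and $G_q-mA$ is nef. So Fujita vanishing gives $m_0$ such that, for $m\ge m_0$, the composite
\[ F^e_*\cE(G_q)\to\cE(G) \]
is generically surjective for every $q$. We may also assume that $G$ is very ample on $X_\eta$ and that $m>\beta$.

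Now choose $m\ge m_0$ and $a$ with
\[ \tau m-\tau\beta<a\le\tau m . \]
This is possible: take $a=\tau m$ if $\tau$ is rational, and use the density of the multiples of $\tau$ modulo $1$ otherwise. Choose a rational $\eps>0$ with $a-\eps>\tau(m-\beta)$. Then $(G_q-\lfloor\eps q\rfloor M)/q$ converges to
\[ (m-\beta)A+(a-\eps)M-K_X, \]
which is $\eta$-ample. By Lemma \ref{lem:eta}(1), for large $q$ the sheaf $\cE(G)$ is generically a quotient of a sum of copies of $F^e_*\cO(\lfloor\eps q\rfloor M)$. By Proposition \ref{prop:jets} and Lemma \ref{lem:eta}(2), $G$ is $\eta$-ample. As this is an open condition, $a/m>\tau$, a contradiction.
\end{proof}

\section{Slopes of direct images}\label{sec:slopes}

We fix a very ample divisor $L$ on $X$ such that
\begin{itemize}
\item $\cE(L-M)$ is spanned, and the section ring of $L$ on $X_\eta$ is generated in degree one,
\item $F^e_*\cO_X(qL)$ is globally generated for all $e$, and
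\item the traces $F^e_*\cE(qlL+(1-q)K_X)\to\cE(lL)$ are generically surjective for all $e,l\ge1$.
\end{itemize}
Any large multiple of an ample divisor will do, by Castelnuovo--Mumford regularity and the Fujita argument just used.

\subsection{The horizontal degree}
There is a degree $\delta$ such that
\begin{equation}\label{eq:delta}
\delta(N)=\deg N\ \text{ for basic }N,\qquad \inf\{\delta(L+N): N\text{ basic},\ L+N\text{ big}\}=0 .
\end{equation}
If $s=n$, all divisors are basic and we take $\delta=\deg$. If $s<n$, then $L$ is not in the span of the basic classes. Conditions \eqref{eq:delta} then define a linear form on the span of $L$ and the basic classes, because $\deg N\ge-\deg L$ when $L+N$ is big. This form is positive on the big classes of that subspace. By the Hahn--Banach theorem it extends to a form that is positive on the whole big cone. In \eqref{eq:delta} it suffices to use divisors $N$ with coefficients in $\bZ[1/p]$, and we do so.

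\begin{proposition}\label{prop:ss}
We have $\delta(K_X)=0$, and $F^{e*}F^e_*\cO_X(G)$ is $\delta$-semistable of slope $\delta(G)$ for every $G$ and $e$.
\end{proposition}

\begin{proof}
Let $A=L+N$ be big, and put $\cM=F^e_*\cO_X(qA)$ for $e\gg0$. By Theorem \ref{thm:pos} and Lemma \ref{lem:eta}, the sheaf $\cE(qA-\lfloor\eps q\rfloor M)$ is spanned for small $\eps$. So $f_*\cM$ is virtually spanned. Since $\cM$ is globally generated on $X_\eta$, it is virtually spanned too. By \eqref{eq:slope},
\[ 0\le\delta\mu(\cM)=\delta(A)+\tfrac{q-1}{2q}\,\delta(K_X). \]
Here $\delta(A)$ is arbitrarily small and $\delta(K_X)\le0$. So $\delta(K_X)=0$, and the modules $\cM$ have arbitrarily small slope. By Lemma \ref{lem:module}, $F^{e_0*}F^{e_0}_*\cO_X$ is semistable of degree zero for every $e_0$. Its graded pieces $T^i$ have degree zero, so they are semistable as well. Now apply \eqref{eq:filtration} to $\cO_X(G)$.
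\end{proof}

\subsection{Inseparable fibers}
The next lemma is what allows $f$ to be inseparable. Let $\kappa$ be the perfect closure of $k(S)$. Let $\cJ_e\subseteq F^e_*\cO_X$ be the saturated subalgebra with generic fiber $k(X)^{1/q}\cap k(X)\kappa$.

\begin{lemma}\label{lem:J}
We have $\delta\mu(\cJ_e)=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:ss}, the slope is at most zero. If it is negative, then $F^e_*\cO_X/\cJ_e$ has a semistable subsheaf $\cP$ of slope $\mu_0>0$.

Fix $\eps>0$ and take $e'\gg e$. The field $E=k(X)k(S)^{1/q'}$ then meets $k(X)^{1/q}$ exactly in the generic fiber of $\cJ_e$. Let $\cM=F^{e'}_*\cO_X(\lfloor\eps q'\rfloor M)$, and let $\cW\subseteq\cM$ be the saturated subsheaf with generic fiber $E$. Put $r=\rk\cW$. By Proposition \ref{prop:jets}, $\cW$ is virtually spanned.

Multiplication induces a map $\cP\otimes\cW\to\cM/\cW$. Its image is generically a non-zero $E$-vector space, so its rank lies between $r$ and $r\rk\cP$. On a cover, this image is generically generated by copies of $\cP$, so its degree is at least $\mu_0r$. Its preimage in $\cM$ thus has degree at least $\mu_0r$ and rank at most $r(1+\rk\cP)$. But $\cM$ is semistable of slope at most $\eps\deg M$. For small $\eps$ this is a contradiction.
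\end{proof}

\begin{proposition}\label{prop:upper}
We have $\deg K_S\le0$, and $\deg\mu(\fs\cE(G))\le\delta(G)$ for every divisor $G$.
\end{proposition}

\begin{proof}
Let $\cW$ be $\cO_X(G)$ or $F_*\cO_X$. In the second case $f_*\cW=F_*\cO_{S^\circ}$. By \eqref{eq:slope} and \eqref{eq:delta}, it is enough to show that $\delta\mu(\fs f_*\cW)\le\delta\mu(\cW)$.

The algebra $\cJ_e$ factors $F^e$ as $X\xrightarrow{\rho}X_e\xrightarrow{\pi}X$. Here $X_e$ is normal, $\pi_*\cO_{X_e}=\cJ_e$, and $k(X_e)=k(X)\cap(k(X)\kappa)^q$. On divisors, $\pi_*=(\deg\pi/q)\rho^*$. Therefore
\[ \mu(F^e_*\cW)=\mu(\cJ_e)+\tfrac1q\,\mu(\rho^*\rho_*\cW). \]
By Lemma \ref{lem:J}, the quotient $\rho^*\rho_*\cW$ of $F^{e*}F^e_*\cW$ has the same slope $\delta\mu(\cW)$ as $F^{e*}F^e_*\cW$. The latter is semistable by Proposition \ref{prop:ss}. So $\rho^*\rho_*\cW$, which is locally free in codimension one, is semistable modulo torsion.

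As $k(S)\subseteq k(X_e)$, there is a natural map $f^*f_*\cW\to\rho^*\rho_*\cW$ on $U$. It remains to see that it is generically injective for $e\gg0$. Equivalently, a $k(S)$-basis of $H^0(X_\eta,\cW)$ should stay independent over $k(X_e)$.

The field $k(X)\kappa$ is finitely generated over the perfect field $\kappa$, which is algebraically closed in it. Hence $\bigcap_e(k(X)\kappa)^q=\kappa$, and the decreasing fields $k(X_e)$ intersect in $k(X)\cap\kappa=k(S)$. The $k(X)$-spans of the spaces of relations over $k(X_e)$ decrease with $e$, so they stabilize. The reduced echelon basis of the limit has entries in every $k(X_e)$, hence in $k(S)$. So the limit is zero.
\end{proof}

\subsection{Normalizing the polarization}

\begin{theorem}\label{thm:slopes}
We have $K_S\equiv0$ on $X$. Moreover, after replacing $L$ by a multiple, there is a divisor $\Theta\ge M$ on $S^\circ$ such that $D=L-\Theta$ and $\cR_l=\cE(lD)$ satisfy the following:
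\begin{enumerate}
\item $D+\eps M$ is $\eta$-ample for every rational $\eps>0$,
\item $c_1(\fs\cR_l)\equiv0$ for every $l\ge0$, and
\item $\cR_1^{\otimes l}\to\cR_l$ is surjective in codimension one.
\end{enumerate}
\end{theorem}

\begin{proof}
The sheaves $\fs F^e_*\cO(\lfloor\eps q\rfloor M)$ are virtually spanned. So $K_S$ is pseudo-effective on $X$, by \eqref{eq:slope}, and Proposition \ref{prop:upper} gives $K_S\equiv0$. These sheaves then have arbitrarily small $H$-slope, and Lemma \ref{lem:module} applies to the algebras $\fs F^{e_0}_*\cO$. As in Proposition \ref{prop:ss}, it follows that $\fs F^e_*\cO(N)$ is strongly $H$-semistable of slope $(\deg N)/q$, for every divisor $N$ on $S^\circ$.

Let $A=L+N$ be big and let $l\ge1$. By Theorem \ref{thm:pos} and Lemma \ref{lem:eta}, $\cE(qlA+(1-q)K_X)$ is spanned for $e\gg0$. Using the trace, we see that $\cE(lL)$ is generically a quotient of a sum of copies of $F^e_*\cO(-qlN)$. So every torsion-free quotient of $F^{j*}\fs\cE(lL)$ has $H$-slope at least $-p^jl\deg N$. By \eqref{eq:delta}, the supremum of $-\deg N$ is $\delta(L)$. Comparing with Proposition \ref{prop:upper}, we find that $\fs\cE(lL)$ is strongly $H$-semistable of slope $l\delta(L)$.

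This holds for every choice of $H$, each with its own $\delta$. So the numerical class $\mu(\fs\cE(lL))/l$ is independent of $l$. It is represented by the $\bQ$-divisor $\Theta_0=c_1(\cE(L))/\rk\cE(L)$. We may choose $\Theta_0\ge M$, because $\cE(L-M)$ is spanned.

If $L+N$ is big, then $\cE(l(L+N))$ is spanned for suitable $l$. So $\Theta_0+N$ is pseudo-effective, and its $H$-degree is $\delta(L+N)$. As this number tends to zero, the class of $N$ tends to $-\Theta_0$. Hence $L-\Theta_0$ is pseudo-effective.

Multiply $L$ and $\Theta_0$ by a common integer to obtain an integral $\Theta$. Then (2) holds. The divisor $D+\eps\Theta=(1-\eps)D+\eps L$ is big for $0<\eps<1$, and $aM-\Theta$ is linearly equivalent to an effective divisor for $a\gg0$. So (1) follows from Theorem \ref{thm:pos}. Finally, the pullback of the map in (3) is a generically surjective map between $H$-semistable sheaves of degree zero. It is therefore surjective in codimension one.
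\end{proof}

\section{Numerical flatness}\label{sec:flat}

Theorem \ref{thm:Sh} is clear for curves, so we assume $n\ge2$.

\begin{theorem}\label{thm:flat}
For $i\in\{0,1\}$ and every $e_0$, the sheaf $\cV=\fs F^{e_0}_*\cR_i$ is a numerically flat vector bundle.
\end{theorem}

\begin{proof}
Put $\cF_{e,l,m}=\fs F^e_*(\cR_l(mM))$. Let $k_0$ be a countable algebraically closed field of definition for all our data. Let $\Sigma\subseteq X$ be a complete intersection surface of members of $|H|$, generic over $k_0$. All the $\cF_{e,l,m}$ are locally free along $\Sigma$. The generic point of any curve in $\Sigma$ lies over a point of codimension at most one of the $k_0$-model of $X$. So statements that hold in codimension one hold at that point.

We have $c_1(\cV)\equiv0$. If $\cV^\vee|_\Sigma$ is nef, then $\cV|_\Sigma$ is numerically flat, and the theorem follows from Proposition \ref{prop:Langer}. So suppose that $\nu\colon C\to\Sigma$ is a non-constant map from a smooth projective curve, and that $\cP\subseteq\nu^*\cV$ is a line subbundle of positive degree. Let $x$ be the geometric generic point of $C$, let $y=f(x)$, and let $b\in\cV(x)$ span $\cP(x)$.

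\emph{Step 1: multiplication by $b$ has large rank.} By flatness of $f$, the base change map
\[ \cV(x)\to H^0\big(U_y,F^{e_0}_*\cO_X(iD)|_{U_y}\big) \]
is injective, since this is so over points of codimension at most one. Choose a finite subscheme $T\subseteq U_y$ on which $b$ is non-zero. Choose $c>1$ such that the sections of $(c-1)L$ restrict onto those on $T$. Then the global sections of $F^e_*\cO_X(qcL)$ span its restriction to $T$, for every $e$.

For rational $0<\eps<1$ and $e\gg0$, put
\[ m=\lfloor\eps q\rfloor,\qquad \cF=\cF_{e,\,cq,\,m},\qquad \cF'=\cF_{e,\,cq+iq/q_0,\,m}. \]
There is a multiplication map $\cV\otimes\cF\to\cF'$. After trivializing $\Theta$ and $M$ near $y$, the space $\cF(x)$ maps onto $F^e_*\cO_X(qcL)|_T$. This is a free module of rank $(q/q_0)^n$ over $F^{e_0}_*\cO_X|_T$. Hence $b\colon\cF(x)\to\cF'(x)$ has rank at least $(q/q_0)^n$.

\emph{Step 2: estimates.} The constants $a_j$ below do not depend on $\eps$ or $e$.

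The ranks of $\cF$ and $\cF'$ are at most $a_1q^n$, and $\mu(\cF)\equiv\mu(\cF')\equiv(m/q)M$. For both values of $l$, the sheaf $\cR_l((m-\lfloor\eps q/2\rfloor)M)$ is spanned, by Theorem \ref{thm:slopes}(1) and Lemma \ref{lem:eta}. So $\cF$ and $\cF'$ are virtually spanned, by Proposition \ref{prop:jets}. We apply Lemma \ref{lem:det} at a point of $\nu(C)$, and we replace $C$ by an \'etale cover, normalizing degrees accordingly. We obtain globally generated subsheaves $\cG\subseteq\nu^*\cF$ and $\cG'\subseteq\nu^*\cF'$ of corank at most $a_2\eps q^n$.

Choose $a$ with $\cR_1(aM)$ globally generated. By Theorem \ref{thm:slopes}(3), in codimension one $\cR_l(mM)$ is a quotient of a sum of copies of $\cO((m-al)M)$. Here $l\le(c+1)q$. By regularity on $S$, the sheaves $F^e_*\cO((m-al)M)\otimes\cO(a'M)$ are globally generated for a fixed $a'$. So $\nu^*\cF'(a'M)$ is spanned, and each quotient of $\nu^*\cF'$ has degree at least $-a_3$ times its rank.

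\emph{Step 3: the contradiction.} Let $\cI\subseteq\nu^*\cF'$ be the image of $\cP\otimes\cG$. It has slope at least $\deg\cP$ and rank at least $(q_0^{-n}-a_2\eps)q^n$. The sheaf $(\cI+\cG')/\cI$ is globally generated, and $\nu^*\cF'/(\cI+\cG')$ has rank at most $a_2\eps q^n$. Adding degrees and dividing by $q^n$ gives
\[ a_1\eps\,|M\cdot C|\ \ge\ q^{-n}\deg\nu^*\cF'\ \ge\ (q_0^{-n}-a_2\eps)\deg\cP-a_2a_3\eps . \]
This is false for small $\eps$.
\end{proof}

\section{The Shafarevich morphism}\label{sec:morphism}

Put $\cA_e=\fs F^e_*\cO$. For a divisor $N$ on $S^\circ$, put $\cL_e(N)=\fs F^e_*\cO(N)$. This is a reflexive $\cA_e$-module, invertible over $U$. Its sections on a cover $X'$ are those of $\cO(N)$ on $S'^\circ$. There are natural maps $\cA_e\to F^e_*\cO_X$ and $\cL_e(N)\to F^e_*\cO_X(N)$.

\begin{lemma}\label{lem:local}
Let $x\in X$ be a closed point.
\begin{enumerate}
\item The ring $R_x=\varprojlim_e(F^{e*}\cA_e)(x)$ is a power series ring in $s$ variables, and $(F^{e*}\cA_e)(x)=R_x/\fm^{[q]}$.
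\item A numerically flat $\cA_e$-module that is generically free is locally free.
\item For $N\in\bZ K_S+\bZ\Theta$, the $\cA_e$-module $\cL_e(N)$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over $U$, the algebra $F^{e*}\cA_e$ is the pullback of the $e$-th Frobenius neighbourhood of the diagonal of $S^\circ$. The augmentation and the transition maps extend to $X$, and they are surjective by Proposition \ref{prop:Langer}. Let $\cI$ be the augmentation ideal. Then $\cI/\cI^2$ is numerically flat, and it equals $\fs\Omega_{S^\circ}$. So the fiber $(F^{e*}\cA_e)(x)$ is a local algebra of embedding dimension $s$ and length $q^s$. The $q$-th power of each element of its maximal ideal vanishes. It is therefore $k[t_1,\dots,t_s]/(t_1^q,\dots,t_s^q)$.

(2) For such a module $\cV$, the quotient $F^{e*}\cV/\cI F^{e*}\cV$ is a vector bundle. So each fiber of $\cV$ has $q^{-s}\rk\cV$ generators, and it is free by a count of lengths.

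(3) By duality and (1), $\cL_e(K_S)\cong\cA_e^\vee\otimes\cO_X(K_S)$ is invertible. It remains to treat $\Theta$. By (2) and Theorem \ref{thm:flat}, the module $\fs F^e_*\cR_1$ has an $\cA_e$-basis $(v_j)$ near $x$. By reflexivity, $\fs F^e_*\cE(L)=\bigoplus_j\cL_e(\Theta)v_j$ there. A global section of $L$ that does not vanish at $x$ can thus be written as $\sum u_jv_j$. Evaluating in $F^e_*\cO_X(L)$, we see that some $u_j$ maps to a generator of the $F^e_*\cO_X$-module $F^e_*\cO_X(\Theta)$ near $x$. Then $u_j\colon\cA_e\to\cL_e(\Theta)$ is an isomorphism at the points of $U$ near $x$. By reflexivity it is an isomorphism near $x$.
\end{proof}

For $N$ as in (3), we have $\cL_e(N)\otimes_{\cA_e}F^e_*\cO_X=F^e_*\cO_X(N)$, since this holds over $U$. The \emph{order} of an element of $\cL_e(N)(x)$ refers to the maximal ideal of $\cA_e(x)$.

\begin{lemma}\label{lem:order}
For each $x$ there is a constant $c_0$ with the following property. For every $l\gg0$, some section of $K_S+l\Theta$ on $S^\circ$ has order at most $c_0$ in $\cL_e(K_S+l\Theta)(x)$ whenever $q>c_0$.
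\end{lemma}

\begin{proof}
We first show that $\Theta$ is nef on $X$. The bundle $F^{e*}\cL_e(m\Theta)$ is filtered by the bundles $(\cI^j/\cI^{j+1})(m\Theta)$. So if $\Theta$ is negative on a curve, then all sections of $\cL_e(m\Theta)$ on all covers vanish over that curve, for $m>0$. Take $m=\lfloor\eps q\rfloor$ and $e\gg0$. Then $\cL_e(m\Theta)$ is virtually spanned, because $\Theta\ge M$. It has rank $q^s$ and degree at most $\eps q^s\deg\Theta$. For small $\eps$ this contradicts Lemma \ref{lem:det}.

By Fujita vanishing there is a divisor $L_0$ such that $L_0+l\Theta$ is free for all $l\ge0$. Since $\Theta\ge M$, we have $\cE(L_0)\subseteq\bigoplus_j\cO(K_S+l_0\Theta)w_j$ for some $l_0$ and some basis $(w_j)$ of $H^0(X_\eta,L_0)$. A section of $L_0+l\Theta$ that does not vanish at $x$ can be written as $\sum u_jw_j$, with $u_j\in H^0(S^\circ,K_S+(l+l_0)\Theta)$. The $w_j$ are fixed. So some $u_j$, viewed as a section on $X$, vanishes at $x$ to order at most a constant $c_0$. The same bound holds in $\cL_e(x)$, because $\cA_e(x)\to(F^e_*\cO_X)(x)$ is a local homomorphism.
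\end{proof}

\begin{proposition}\label{prop:gg}
The bundle $\cL_1(K_S+\Theta)$ is globally generated on some cover.
\end{proposition}

\begin{proof}
By Noetherianity it is enough to treat one closed point $x$. Let $\lambda\ne0$ be a linear form on $\cL_1(K_S+\Theta)(x)$. We look for a section, on some cover, on which $\lambda$ does not vanish.

The Frobenius trace of $S^\circ$ gives
\[ \Tr\colon\cL_{e+1}(K_S+q\Theta)\to\cL_1(K_S+\Theta). \]
It identifies the source with $\mathcal Hom_{\cA_1}(\cA_{e+1},\cL_1(K_S+\Theta))$ over $U$, and hence everywhere. By Lemma \ref{lem:local}(2), $\cA_{e+1}$ is locally free of rank $q^s$ over $\cA_1$. Let $\Lambda=\cA_{e+1}(x)$, of dimension $(pq)^s$, and trivialize the invertible modules at $x$. It follows that the bilinear form $(a,b)\mapsto\lambda\Tr(ab)$ on $\Lambda$ has rank at least $q^s$.

Fix a small $\eps$, take $e\gg0$, and put $m=\lfloor\eps pq\rfloor$. Lemma \ref{lem:order} gives a section $u$ of $K_S+(q-2m)\Theta$ of order at most $c_0$. Looking at an initial monomial of $u$, we get $\dim\Lambda/u\Lambda\le c_0(pq)^{s-1}$. So the form $(a,b)\mapsto\lambda\Tr(abu)$ has rank at least $q^s-c_0(pq)^{s-1}$.

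By Lemma \ref{lem:det}, the sections of $m\Theta$ on some cover span a subspace of $\Lambda$ of codimension at most $\eps(pq)^s\deg\Theta$. For small $\eps$ this is less than half the rank of the form, so the subspace is not isotropic. Hence $\lambda\Tr(abu)\ne0$ for some sections $a$ and $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sh}]
Let $X'$ be the cover of Proposition \ref{prop:gg}. Then $|K_S+\Theta|$ is free on $X'$. Let $f'\colon X'\to Y$ be the Stein factorization of the morphism it defines. We have $k(Y)\subseteq k(S')$.

Let $x\in X'$ be a closed point and put $y=f'(x)$. A function in $k(S')$ that is regular at $x$ gives a section of each $\cA_e$ near $x$, by reflexivity. This defines a local homomorphism $\wh\cO_{Y,y}\to R_x$. Ratios of sections of $K_S+\Theta$ span $R_x/\fm^{[p]}$, so the homomorphism is surjective. Its source is a domain of dimension at most $s$, since $Y$ is normal. So it is an isomorphism.

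Thus $Y$ is smooth of dimension $s$, we have $k(Y)=k(S')$, and $f'^*\Omega_Y$ is isomorphic to the pullback of the numerically flat bundle $\fs\Omega_{S^\circ}$. This proves (1), and (2) follows from Proposition \ref{prop:Sh}.

The same argument applies to each higher cover $X''$. The resulting finite map $Y''\to Y$ induces an isomorphism on differentials, so it is \'etale, and $X''=X'\times_YY''$. This proves (3).
\end{proof}

\section{Numerically flat cotangent bundles}\label{sec:Nori}

For globally $F$-split varieties, the next statement follows from \cite{MS,EY}.

\begin{theorem}\label{thm:Alb}
Let $Y$ be a smooth projective variety of positive dimension with $\Omega_Y$ numerically flat. Then some finite \'etale cover of $Y$ has non-trivial Albanese variety.
\end{theorem}

\subsection{Reduction to finite fields}
The hypothesis on $\Omega_Y$ is equivalent to semistability together with the vanishing of two Chern numbers \cite[Proposition 2.2]{EY}. So it is preserved by spreading out and specializing. \'Etale covers of a special fiber lift to the geometric generic fiber, and $\dim\Alb=b_1/2$ is constant in smooth proper families. It is therefore enough to derive a contradiction from the following situation.

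\begin{setting}
The variety $Y$ is defined over a finite field $\bF$ and has a rational point. The bundle $\Omega_Y$ is numerically flat, and every \'etale cover of $\overline Y=Y_{\overline\bF}$ has trivial Albanese variety.

Let $\Pi=\Pi^0\rtimes\Pi_{\rm red}$ be the Nori fundamental group scheme of $Y$ \cite{Nor}, so that $\Pi(\overline\bF)=\pi_1(\overline Y)$. Its representations correspond to the numerically flat bundles on $Y$, as these are essentially finite over a finite field (see \cite[Lemma 2.5]{PZ}). We write $\varphi$ for the $|\bF|$-power Frobenius of any $\bF$-scheme. Subgroup schemes, including commutator subgroups, are closed.
\end{setting}

The finite commutative quotients of a Nori fundamental group scheme are Cartier dual to the finite subgroup schemes of $\Pic^\tau$. Hence, over $\overline\bF$,
\begin{equation}\label{eq:ab}
\Pi^0\rtimes\Gamma_1\ \text{ has finite abelianization for every open subgroup }\Gamma_1\subseteq\pi_1(\overline Y).
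\end{equation}

\subsection{$p$-adic monodromy}
We use two results on $F$-isocrystals.
\begin{enumerate}
\item[(a)] Let $\cM$ be an irreducible overconvergent $F$-isocrystal with $\overline\bQ_p$-coefficients on a smooth variety over a finite field, with determinant of finite order. Its Frobenius eigenvalues are algebraic numbers. They have absolute value $1$ at all archimedean places and at all finite places not above $p$. For every automorphism of $\overline\bQ$, the conjugate eigenvalues are those of another such $F$-isocrystal, called a companion \cite{Ked1,Ked2}.
\item[(b)] On a smooth projective variety with $\mu_{\max}(\Omega)\le0$, every $F$-isocrystal has constant slopes \cite[Theorem C]{BPZ}.
\end{enumerate}
The way we combine them follows Koshikawa \cite{Kos}.

\begin{lemma}\label{lem:padic}
Let $G$ be a $p$-adic Lie quotient of $\pi_1(\overline Y)$ whose kernel is normal in $\pi_1(Y)$. Then $G$ is finite.
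\end{lemma}

\begin{proof}
By \eqref{eq:ab}, the Lie algebra of $G$ is perfect. Suppose it is non-zero, and let $\mathfrak s$ be a simple quotient of it over $\overline\bQ_p$. After passing to an \'etale cover, $\pi_1(Y)$ acts on $\mathfrak s$ through a Zariski dense subgroup of the adjoint group. By \cite{Cre}, this representation corresponds to an irreducible unit-root $F$-isocrystal with trivial determinant. It is overconvergent, because $Y$ is proper.

By (b), each companion has constant slopes, and so it has a slope filtration \cite[\S4]{Ked3}. A companion is irreducible with determinant of finite order, so it is unit-root. Thus the Frobenius eigenvalues have absolute value $1$ at every place, and they are roots of unity. They have bounded degree over $\bQ_p$, so there are finitely many of them. By the Chebotarev theorem, the characteristic polynomial takes finitely many values on the adjoint group. This is absurd.
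\end{proof}

\subsection{Solvability}
By \eqref{eq:filtration}, $\varphi_*$ preserves numerically flat bundles. Every such bundle $\cV$ is a quotient of $\varphi^*\varphi_*\cV$, so $\varphi\colon\Pi\to\Pi$ is a closed immersion. By adjunction, $\varphi_*\cO_Y$ corresponds to the ring of functions on $\Pi/\varphi\Pi$. So $\varphi\Pi^0$ has index $Q=|\bF|^{\dim Y}$ in $\Pi^0$.

For a subgroup scheme $N\subseteq\Pi^0$, put $d(N)=[N:\varphi N]$. In a finite group scheme, the index of the image of $\varphi$ is the order of its kernel. Comparing kernels in the finite quotients of $\Pi^0$, we get $d(N)\le Q$. Moreover, $N$ is infinite unless it is trivial, because $\varphi$ is injective.

Let $A$ be a commutative quotient of $N$. Its covariant Dieudonn\'e module is a compact $\bZ_p[[\varphi]]$-module on which $\varphi$ has finite cokernel. So it is a finitely generated torsion module. The structure theory of such modules gives two facts.
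\begin{enumerate}
\item[(i)] If $A$ is infinite, then $|\coker(\varphi|A)|>|\ker(\varphi|A)|$.
\item[(ii)] For $a\gg0$, the group $p^aA$ is the Tate module of a $p$-divisible group, possibly zero.
\end{enumerate}

\begin{proposition}\label{prop:solvable}
There is an open solvable subgroup $\Phi\subseteq\Pi^0$ that is normal in $\Pi$.
\end{proposition}

\begin{proof}
Filter the identity component of a finite quotient of $\Pi$ by its Frobenius kernels. The layers have height one, and their Lie algebras are $\bF$-representations of $\Pi$ of dimension at most $\log_pQ$. By Proposition \ref{prop:Langer} and the finiteness of $\bF$, there are finitely many such representations. (Boundedness is used in a similar way in \cite{EM}.) Let $\Phi$ be the intersection of their kernels with $\Pi^0$. A group scheme of height one is determined by its restricted Lie algebra, so $\Phi$ centralizes all the layers. Hence $\Phi$ is pro-nilpotent.

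Let $1\ne N\subseteq\Phi$, and put $N'=[N,N]$ and $A=N/N'$. \emph{We claim that $A$ is infinite.} Otherwise $\varphi^mN\subseteq N'$ for some $m$. By induction, $\varphi^{mj}N$ then lies in the $j$-th derived subgroup of $N$. That subgroup lies in the term $\gamma_{2^j}$ of the lower central series, so $[N:\gamma_{2^j}]\le Q^{mj}$. In particular no $\gamma_i$ is trivial. As $N$ is pro-nilpotent, the series decreases strictly, and $[N:\gamma_{2^j}]\ge p^{2^j-1}$. For large $j$ this is a contradiction.

We have $d(N)=|\coker(\varphi|A)|\cdot[N':N'\cap\varphi N]$. Since $\varphi$ is injective, we also have $[N'\cap\varphi N:\varphi N']=|\ker(\varphi|A)|$. By (i), it follows that $d(N')<d(N)$. So the derived series of $\Phi$ terminates.
\end{proof}

\subsection{Tate modules}
Let $\Phi=\Phi_0\supset\dots\supset\Phi_\ell=1$ be the derived series, and let $T_i$ be the Tate module that (ii) attaches to $\Phi_i/\Phi_{i+1}$. The group scheme $\Pi$ acts on $T_i$ by conjugation. Fix $j_0$ with $\varphi^{j_0}\Pi^0\subseteq\Phi$.

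\begin{lemma}\label{lem:up}
Let $N\subseteq N_1$ be normal subgroups of an affine group scheme $G$, with $N_1/N$ commutative and killed by $m$. If $\chi\colon N\to C$ is a $G$-invariant homomorphism to a commutative group scheme, then $\chi^{2m}$ extends to a $G$-invariant homomorphism $N_1\to C$.
\end{lemma}

\begin{proof}
In $N_1/\ker\chi$, commutators are central and killed by $m$. So $(gh)^{2m}=g^{2m}h^{2m}$ there, and $g\mapsto\chi(g^{2m})$ is the required homomorphism.
\end{proof}

\begin{lemma}\label{lem:nonzero}
Some $T_i$ is non-zero.
\end{lemma}

\begin{proof}
Otherwise all the $\Phi_i/\Phi_{i+1}$ are killed by some $m$. Put $w=(2m)^\ell$. Let $\cL$ be an ample line bundle on $Y$, and let $\cM=\varphi^e_*\cL$, of rank $r=Q^e$. By \eqref{eq:filtration}, the algebra $\mathcal End(\cM)$ is numerically flat. It therefore defines a homomorphism $\Pi\to\mathrm{PGL}_r$. Let $G=\Pi\times_{\mathrm{PGL}_r}\mathrm{SL}_r$, a central extension of $\Pi$ by $\mu_r$, and let $\widetilde\Phi\subseteq G^0$ be the preimage of $\Phi$.

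Applying Lemma \ref{lem:up} $\ell$ times gives a $G$-invariant character $\chi$ of $\widetilde\Phi$ of weight $w$ on $\mu_r$. Extend it to $\widetilde\Phi\rtimes G_{\rm red}$, trivially on the second factor. The $w$-th tensor power of the standard representation, twisted by $\chi^{-1}$, descends to $\Phi\rtimes\Pi_{\rm red}$. This group contains $\varphi^{j_0}\Pi$. So $\varphi^{j_0*}\cM^{\otimes w}$ is the twist of a numerically flat bundle by a line bundle. By \eqref{eq:slope}, that line bundle has numerical class $w|\bF|^{j_0-e}c_1(\cL)$. For $e\gg0$ this class is not integral, a contradiction.
\end{proof}

\begin{lemma}\label{lem:invariant}
Let $T=T_i$ be non-zero. Then there is a $\Pi^0$-invariant surjection $\pr\colon T\to T'$ onto a non-zero Tate module.
\end{lemma}

\begin{proof}
Choose integers $u>0$ and $b$ such that $b$ is the smallest $p$-adic valuation of an eigenvalue of $\varphi^u$ on the Dieudonn\'e module of $T$. Put $\psi=p^{-b}\varphi^u$. Let $T'$ be the largest torsion-free quotient of $T$ on which $\psi$ has unit eigenvalues. There is $c$ such that, for all $j\ge0$, the maps $p^c\psi^j$ and $p^c\psi^{-j}$ are endomorphisms of $T$ and of $T'$, respectively.

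Let $g$ be a point of $\Pi^0$ with values in an $\bF$-algebra. Frobenius commutes with the action map, so
\[ p^{2c}\pr\circ(g-1)=(p^c\psi^{-j})\circ\pr\circ\big(\varphi^{uj}(g)-1\big)\circ(p^c\psi^j). \]
For each $l$, the action of $\Pi^0$ on $T/p^lT$ factors through a finite connected group scheme. So $\varphi^{uj}(g)$ acts trivially on $T/p^lT$ for $j\gg0$. The left-hand side thus lands in $\bigcap_lp^lT'=0$. As $T'$ is torsion-free, $\pr\circ g=\pr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Alb}]
Let $i$ be minimal with $T=T_i\ne0$, and extend scalars to $\overline\bF$. The group $\Aut(T)$ is a compact $p$-adic Lie group, and the action of $\pi_1(\overline Y)$ on $T$ is defined over $\bF$. By Lemma \ref{lem:padic}, its kernel $\Gamma_1$ is open, and it is stable under $\varphi$.

By Lemma \ref{lem:invariant}, the composite $\Phi_i\to T\to T'$ is surjective and invariant under $\Pi^0\rtimes\Gamma_1$. The layers above $\Phi_i$ are killed by a power of $p$. So Lemma \ref{lem:up} extends a non-zero multiple of this map to an invariant homomorphism $\Phi\to T'$. Extend it further to $\Phi\rtimes\Gamma_1$, trivially on $\Gamma_1$, and precompose with $\varphi^{j_0}$. The result is a homomorphism $\Pi^0\rtimes\Gamma_1\to T'$ with infinite image. This contradicts \eqref{eq:ab}.
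\end{proof}

\section{Weak Beauville--Bogomolov decomposition}

Fundamental groups of proper schemes and augmented irregularities are unchanged by algebraically closed extensions of $k$. So we may enlarge $k$ whenever we apply Theorem \ref{thm:Sh}.

\begin{proof}[Proof of Theorem \ref{thm:BB}]
The hypothesis passes to \'etale covers, so $\wh q(X)\le\dim X$ by Theorem \ref{thm:FZ}. Choose an \'etale cover $Z\to X$ with $\dim\Alb_Z=\wh q(X)$. Theorem \ref{thm:FZ} gives a torsor $B\times V\to Z$ under the kernel $G$ of an isogeny $B\to\Alb_Z$. We replace $Z$ by its \'etale cover $(B\times V)/G^0$, and so we may assume that $G$ is infinitesimal. Then
\[ \pi_1(Z)=\pi_1(B)\times\pi_1(V). \]
The scheme $V$ is a fiber of a flat fibration between smooth varieties. So it is a connected local complete intersection, and $\omega_V$ is the restriction of $\omega_X$.

\emph{We claim that $\pi_1(V)$ is finite.} Suppose not, and apply Theorem \ref{thm:Sh} to the quotient $\Gamma=\pi_1(V)$ of $\pi_1(Z)$. By Theorem \ref{thm:Alb}, the base $Y$ has an \'etale cover with non-trivial Albanese variety. We obtain an \'etale cover $Z'\to Z$ and a non-constant morphism $\alpha\colon Z'\to A$ to an abelian variety that contracts the subvarieties with finite monodromy through very general points.

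Every point of $Z'$ lies on a component of the preimage of the image of some $B\times\{v\}$. Such a component has trivial monodromy in $\Gamma$, and it maps onto $\Alb_Z$. So a very general fiber of $\alpha$ maps onto $\Alb_Z$. The image of $Z'\to\Alb_Z\times A$ then has dimension greater than $\wh q(X)$. This contradicts the definition of $\wh q(X)$, and the claim follows.

Now $\pi_1(B)$ is an open subgroup of $\pi_1(Z)$, and it is abelian and torsion-free. Repeat the construction, starting from the corresponding cover. The new group $\pi_1(V)$ is finite, and it embeds in a torsion-free group. So it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
We may assume that $\Gamma=\pi_1(X)$ is infinite, and we apply Theorem \ref{thm:Sh}. The base $Y$ has $K_Y\equiv0$, so $\pi_1(Y)$ is virtually abelian by Theorem \ref{thm:BB}. Hence $\Gamma/\Gamma_0$ is virtually abelian. Some open subgroup of $\Gamma$ meets the finite group $\Gamma_0$ trivially, and so $\Gamma$ is virtually abelian too.
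\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ordinary}]
The cover $Z$ of Theorem \ref{thm:BB} is weakly ordinary \cite[Lemma 11.1]{PZ}, and $\pi_1(Z)$ is abelian and torsion-free. Apply \cite[Theorem 1.1]{PZ} to $Z$. The resulting normal variety $V$ has $\wh q(V)=0$, and $\pi_1(V)$ embeds in $\pi_1(Z)$. A normal projective variety with trivial Albanese variety has finite abelianized fundamental group. So $\pi_1(V)$ is finite and torsion-free, and hence trivial.
\end{proof}

\end{document}
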